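\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,times}
\usepackage[colorlinks]{hyperref}

\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\HH}{\mathbf{H}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\bp}{\mathbf{p}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\ag}{\mathfrak{a}}
\newcommand{\hg}{\mathfrak{h}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\pg}{\mathfrak{p}}
\newcommand{\bs}{\backslash}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\inj}{inj}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}

\newtheorem{theorem}{Theorem}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{problem}{Problem}
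\newtheorem*{unremark}{Remark}
\numberwithin{equation}{section}

\title[Quantum Ergodicity and Random Waves in arbitrary rank]{Quantum Ergodicity and Random Waves on locally symmetric spaces of arbitrary rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove Quantum Ergodicity in the Benjamini--Schramm limit for every symmetric space of non-compact type, with finite range test kernels, at all tempered parameters and in shrinking windows. For expander families we show that it is equivalent to Weyl's law. As a consequence, no lower bound on the injectivity radius is needed for irreducible manifolds of dimension at least four, whereas the corresponding statement fails in dimensions two and three. We also disprove, for every symmetric space, the level aspect random wave conjecture of Abert, Bergeron and Le Masson. On normal covers we show that most members of a random eigenbasis do converge to the Gaussian wave.
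\end{abstract}

\maketitle

\section{Introduction}

\subsection*{Quantum Ergodicity in the level aspect}

Berry's model \cite{Berry} predicts that the eigenfunctions of a chaotic system look locally like a Gaussian field. Abert, Bergeron and Le Masson \cite{ABL} turned this prediction into a conjecture in the level aspect, where the eigenvalue stays bounded and the manifold grows. Their Quantum Ergodicity (QE) theorem \cite[Theorem 5]{ABL} confirms it on average for two-point correlations, in rank one. In this paper we prove that theorem in every rank, determine when its uniform discreteness hypothesis is needed, and disprove the conjecture.

Let $G$ be a connected center-free semisimple Lie group without compact factors and let $X=G/K$ be its symmetric space. We write $r$ for the rank of $X$ and $r_0$ for the smallest rank of an irreducible factor, so that $r_0=r$ when $G$ is simple. The spherical functions $\varphi_s$ are indexed by $s\in\ag_\C^*/W$. We normalize the parameter so that the spectrum of $L^2(X)$ is the closed Weyl chamber $\Lambda^+\subset\ag^*$, and we denote by $\mu$ the Plancherel measure on it. A \emph{window} is a bounded Borel set $\Omega\subset\Lambda^+$ with $\mu(\Omega)>0$ and $\mu(\partial\Omega)=0$. The main examples are the balls
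$$I(t,\delta)=\{s\in\Lambda^+ : |s-t|\le\delta\}\qquad(t\in\Lambda^+,\ \delta>0).$$

Let $M=\Gamma\bs X$ be a closed manifold, with $\Gamma\subset G$. An \emph{eigenbasis} is an orthonormal basis $(\phi_j)$ of $L^2(M)$ made of joint eigenfunctions of the invariant differential operators. Let $s_j$ be the parameter of $\phi_j$ and put $N(M,\Omega)=\#\{j:s_j\in\Omega\}$. A \emph{test operator of range $L$} is an operator
$$(\bA f)(x)=a(x)f(x)+\int_X A(x,y)f(y)\,dy,$$
where $a$ and $A$ are $\Gamma$-invariant measurable functions on $X$ and $X\times X$, bounded by $1$, and $A(x,y)=0$ when $d(x,y)>L$. With the notation $\varphi_s(gK,hK)=\varphi_s(g^{-1}h)$, the value predicted by the random wave model for $\langle\bA\phi_j,\phi_j\rangle$ is $\langle\bA\rangle_{s_j}$, where
$$\langle\bA\rangle_s=\frac1{\vol(M)}\int_M\Big(a(x)+\int_XA(x,y)\varphi_s(x,y)\,dy\Big)dx.$$
We measure the error by the quantum variance
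$$\Var_L(M,\Omega)=\sup\ \frac1{N(M,\Omega)}\sum_{s_j\in\Omega}\big|\langle\bA\phi_j,\phi_j\rangle-\langle\bA\rangle_{s_j}\big|^2,$$
the supremum being over all eigenbases and all test operators of range $L$.

Let $M_{\le R}$ be the set of points of injectivity radius at most $R$, let $M_{>R}$ be its complement, and put $v_M(R)=\vol(M_{\le R})/\vol(M)$. A sequence $M_n=\Gamma_n\bs X$ \emph{BS-converges} toward $X$ if $v_{M_n}(R)\to0$ for every $R$. It is an \emph{expander family} if $\inf_n\lambda_1(M_n)>0$, and it is \emph{uniformly discrete} if $\inf_n\inj(M_n)>0$.

\begin{theorem}\label{T:QE}
Let $(M_n)$ be an expander family of closed $X$-manifolds that BS-converges toward $X$. Assume one of the following:
\begin{enumerate}
\item[(a)] the sequence is uniformly discrete;
\item[(b)] the lattices $\Gamma_n$ are irreducible and $\dim X\ge4$;
\item[(c)] the lattices $\Gamma_n$ are irreducible and arithmetic.
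\end{enumerate}
Then $\Var_L(M_n,\Omega)\to0$ for every window $\Omega$ and every $L$. Moreover there is a sequence $\delta_n\to0$, depending only on $(M_n)$, such that for every bounded sequence of balls $I_n$ of radius at least $\delta_n$, and every $L$,
$$N(M_n,I_n)\sim\mu(I_n)\vol(M_n)\quad\text{and}\quad\Var_L(M_n,I_n)\to0.$$
\end{theorem}

Since $|\langle\bA\rangle_s-\langle\bA\rangle_t|\le C_L|s-t|$ on $\Lambda^+$, one may replace $s_j$ by the center of $I_n$ when the radius tends to $0$. In rank one, case (a) thus gives \cite[Theorem 5]{ABL}, with windows that no longer depend on the test kernels. For simple groups of higher rank, expansion follows from property (T) and BS-convergence from \cite[Theorem 1.5]{7s}, so that no hypothesis is left.

\begin{cor}
If $G$ is simple of rank at least $2$, the conclusions of Theorem \ref{T:QE} hold for every sequence of closed $X$-manifolds whose volume tends to infinity.
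\end{cor}

QE in the level aspect began with regular graphs \cite{ALM,BLML} and hyperbolic surfaces \cite{LMS}. For surfaces, off-diagonal matrix elements are treated in \cite{Hippi} and more general observables in \cite{AS}. In higher rank, after \cite{BM,Peterson}, the best result is due to Brumley, Marshall, Matz and Peterson \cite[Theorem 1.1]{BMMP}. They consider uniformly discrete sequences of irreducible lattices, multiplication operators, and a fixed window avoiding finitely many hyperplanes. They also need a spectral gap for a simple factor whose reduced root system is not of type $E_6$, $E_8$, $F_4$ or $G_2$, and they expect the restriction on the type to be unnecessary. Theorem \ref{T:QE} removes each of these restrictions.

The proof comes with a rate, which improves with the rank.

\begin{theorem}\label{T:rate}
Let $\Omega$ be a compact subset of the interior of $\Lambda^+$ and let $\varepsilon,L>0$. There is a constant $C$ with the following property. If $\lambda_1(M)\ge\varepsilon$, $\inj(M)\ge\varepsilon$ and $v_M(R)\le\frac12$, then
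$$\Var_L(M,I(t,\delta))\le C\big(R^{-r_0}+\delta^{-r}v_M(R)\big)\qquad(t\in\Omega,\ C/R\le\delta\le1).$$
\end{theorem}

For congruence covers of a fixed closed arithmetic manifold, $\lambda_1$ is bounded below \cite{Clozel} and $v_M(R)\le e^{CR}\vol(M)^{-c}$ for $R>1$ \cite[Theorem 1.12]{7s}. The variance is then $O((\log\vol M)^{-r_0})$ in all such balls of radius at least $C/\log\vol(M)$.

The proofs in \cite{LMS,ABL,BMMP} average a wave propagator over time and then estimate the volume of an intersection of balls or shells. The restriction on the root system arises in this last step. We use no propagator. We bound directly the block of $\bA$ between two narrow windows, by a trace computation in which the correlations of the test kernel appear. This scheme was introduced for Schreier graphs by Bordenave, Letrouit and Sabri \cite{BLS}, who suggested adapting it to manifolds. To do so we construct approximate spectral projectors that stay bounded on the non-tempered spectrum. Their kernels are dominated by Harish-Chandra's function $\Xi$, and any exponential decay of correlations makes $\Xi^2$ integrable.

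\subsection*{Uniform discreteness and Weyl's law}

Conditions (a), (b) and (c) are used only to count eigenvalues. Here is the exact criterion.

\begin{theorem}\label{T:iff}
Let $(M_n)$ be an expander family of closed $X$-manifolds that BS-converges toward $X$, and let $\Omega$ be a window. Then $\Var_L(M_n,\Omega)\to0$ for every $L$ if and only if
\begin{equation}\label{e:weyl}
N(M_n,\Omega)\sim\mu(\Omega)\vol(M_n).
\end{equation}
For $X=\HH^2$ and $X=\HH^3$ there is such a family for which both properties fail in every window.
\end{theorem}

The bound $\dim X\ge4$ in Theorem \ref{T:QE} is therefore optimal.

\subsection*{The random wave conjecture}

For a smooth unit vector $\phi\in L^2(M)$, let $\nu_\phi$ be the law on $C^\infty(X)$ of $\sqrt{\vol(M)}\,\phi\circ g$, where $g$ is uniform in $\Gamma\bs G$. A random field $F$ is \emph{aperiodic} if almost surely $F\circ h\ne F$ for all $h\in G\setminus\{e\}$. Conjecture 3 of \cite{ABL}, motivated by a theorem of Backhausz and Szegedy on random regular graphs \cite{BS}, concerns uniformly discrete expander families that BS-converge toward $X$. It asserts that the Gaussian wave is the only possible aperiodic limit of the laws $\nu_\phi$, for eigenfunctions $\phi$ in windows shrinking to a given eigenvalue. This is false for every $X$.

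\begin{theorem}\label{T:counter}
For every $X$ there exist an expander family $(M_n)$ of normal congruence covers of a closed $X$-manifold, with $\inj(M_n)\to\infty$, and a dense set of parameters $t\in\Lambda^+$ with the following property. For large $n$ there is a joint eigenfunction $\psi_n$ on $M_n$, of norm $1$ and parameter exactly $t$, such that $\nu_{\psi_n}$ converges to the law of a field $F$ which is aperiodic, uniformly bounded, and satisfies $\E|F(x)|^2=1$. In particular $F$ is not Gaussian.
\end{theorem}

The same construction gives real-valued eigenfunctions of the Laplacian with these properties.

\subsection*{Random eigenbases}

On the same manifolds, a typical eigenfunction does behave as predicted. Let $\nu_{{\rm Gauss},t}$ be the law of the standard complex Gaussian field with covariance $\E[\overline{F(x)}F(y)]=\varphi_t(x,y)$, see \cite[\S3]{ABL}. Fix a bounded distance $\mathsf d$ that induces weak convergence of probability measures on $C^\infty(X)$.

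\begin{theorem}\label{T:random}
Let $(M_n)$ be a sequence of finite normal covers of a closed $X$-manifold that BS-converges toward $X$. In each joint eigenspace of $M_n$ choose an orthonormal basis at random according to Haar measure. Then for every window $\Omega$,
$$\frac1{N(M_n,\Omega)}\,\E\sum_{s_j\in\Omega}\mathsf d(\nu_{\phi_j},\nu_{{\rm Gauss},s_j})\to0.$$
\end{theorem}

No spectral gap is assumed here. In \cite[Theorem 6]{ABL} a Gaussian limit is obtained, on more general manifolds, for random superpositions over a whole window. Such superpositions are not eigenfunctions, whereas Theorem \ref{T:random} is about exact ones. The use of random bases of large eigenspaces goes back to Zelditch \cite{Zel}; see \cite{MTZ} for Cayley graphs.

\medskip

Section \ref{S:test} constructs the test functions and proves local Weyl laws. Section \ref{S:main} contains the main estimate and Section \ref{S:thin} deals with the thin part. Theorems \ref{T:QE}, \ref{T:rate} and \ref{T:iff} are proved in Section \ref{S:QE}, Theorem \ref{T:counter} in Section \ref{S:counter} and Theorem \ref{T:random} in Section \ref{S:random}. Section \ref{S:problems} records what remains open.

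\section{Test functions and local Weyl laws}\label{S:test}

\subsection{Notation}
The letters $C,c$ denote positive constants that may change from line to line. They depend on $X$ and on fixed data such as $\Omega$, $L$ and $\varepsilon$, but not on $M$, the eigenbasis or the test operator. We refer to \cite{GV} for the harmonic analysis recalled here.

Put $o=eK$, $|g|=d(o,go)$ and $\cH=C_c^\infty(K\bs G/K)$. A function $f\in\cH$ has \emph{range} $R$ if it vanishes for $|g|>R$. The operator $T_f\phi(g)=\int_Gf(h)\phi(gh)\,dh$ acts on eigenfunctions of parameter $s$ by the scalar $\hat f(s)=\int_Gf\varphi_s$. We write $f^*(g)=\overline{f(g^{-1})}$. The inversion and Plancherel formulas read
\begin{equation}\label{e:inv}
f=\int_{\Lambda^+}\hat f(s)\overline{\varphi_s}\,d\mu(s),\qquad\|f\|_2^2=\int_{\Lambda^+}|\hat f|^2d\mu.
\end{equation}
The function $\Xi=\varphi_0$ tends to $0$ at infinity and satisfies
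\begin{equation}\label{e:Xi}
|\varphi_s|\le\Xi\quad(s\in\Lambda^+),\qquad\int_G\Xi(g)^2e^{-\beta|g|}dg<\infty\quad(\beta>0).
\end{equation}
Let $\varpi(s)=\prod_\alpha\langle\alpha,s\rangle$, the product being over the indivisible positive roots. On bounded sets the density of $\mu$ is comparable to $\varpi^2$.

Let $\cU\subset\ag_\C^*/W$ be the closed set of parameters for which $\varphi_s$ is positive definite. It contains $\Lambda^+$ and every $s_j$. For $s\in\cU$ we have $|\varphi_s|\le1$ and $\bar s\in Ws$. Choose real homogeneous generators $p_1,\dots,p_r$ of the $W$-invariant polynomials. The map $\bp=(p_1,\dots,p_r)$ is a homeomorphism from $\ag_\C^*/W$ onto $\C^r$, it sends $\cU$ into $\R^r$, and its Jacobian is a non-zero multiple of $\varpi$.

The \emph{local spectral measure} of $M$ at $x=\Gamma gK$ is the measure $\mu_x=\sum_j|\phi_j(x)|^2\delta_{s_j}$ on $\cU$. Thus $N(M,\Omega)=\int_M\mu_x(\Omega)\,dx$. The pre-trace formula is
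\begin{equation}\label{e:pretrace}
\int\hat f\,d\mu_x=\sum_{\gamma\in\Gamma}f(g^{-1}\gamma g)\qquad(f\in\cH).
\end{equation}
If $f$ has range $R$ and $x\in M_{>R}$, both sides equal $f(e)=\int\hat f\,d\mu$.

\subsection{Approximate spectral projectors}\label{s:proj}
Given a compact subset of $\cU$, there is a function $k\in\cH$ of range $\frac12$ such that $0\le\hat k\le1$ on $\cU$ and $\hat k\ge\frac12$ on that subset. Indeed one can take $k=k_1*k_1^*$, where $k_1\ge0$ has integral $1$ and small range. We say that $k$ is \emph{adapted} to the subset. Each $p_i\hat k$ is the transform of an element of $\cH$ of range $\frac12$, obtained by applying an invariant differential operator to $k$. Hence the map
$$\Phi=(\hat k,\hat kp_1,\dots,\hat kp_r):\cU\to\R^{r+1}$$
is bounded. If $P$ is a polynomial of degree $m$, then $\hat k\,P(\Phi)$ is the transform of an element of $\cH$ of range $(m+1)/2$.

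Let $\Omega\subset\Lambda^+$ be compact and let $k$ be adapted to its closed $1$-neighborhood in $\Lambda^+$. For $t\in\Omega$ put
$$u_t(s)=D^{-1}|\Phi(s)-\Phi(t)|,$$
where the constant $D$ is so large that $u_t\le1$ on $\cU$ and $u_t(s)\le|s-t|$ on $I(t,1)$. If $s\in\cU$ and $u_t(s)\le1/(4D)$, then $\hat k(s)\ge\frac14$. Dividing by the first coordinate of $\Phi$ we get
\begin{equation}\label{e:sep}
|\bp(s)-\bp(t)|\le Cu_t(s)\qquad\text{whenever }u_t(s)\le1/(4D).
\end{equation}
It follows that
\begin{equation}\label{e:mass}
\int_{\{u_t\le\eta\}}\hat k^2\,d\mu\le C\eta^r\qquad(\eta>0).
\end{equation}
For small $\eta$ this is a consequence of \eqref{e:sep} and the change of variables $\bp$, since $d\mu\le C|\varpi|\,ds$ on bounded sets. For the other values of $\eta$ it holds because $\hat k\in L^2(\mu)$.

\begin{lem}\label{L:test}
For $t\in\Omega$ and $0<\delta\le1$ there is a function $f=f_{t,\delta}\in\cH$ of range $C/\delta$ such that
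$$-1\le\hat f\le1\ \text{ on }\cU,\qquad\hat f\ge c\ \text{ on }I(t,\delta),\qquad\int\hat f^2\,(1+\delta^{-2}u_t^2)\,d\mu\le C\delta^r.$$
\end{lem}

\begin{proof}
Let $m$ be the largest odd integer not exceeding $1/\delta$. The function
$$q(u)=\frac{\sin(m\arcsin u)}{mu}$$
is an even polynomial of degree $m-1$. It satisfies $|q(u)|\le\min(1,1/(mu))$ on $[0,1]$ and $q\ge2/\pi$ on $[0,1/m]$. As $u_t^2$ is a quadratic polynomial in $\Phi$, we may define $f$ by $\hat f=\hat k\,q(u_t)^{r+1}$. The range and the first two properties are then clear. The integrand in the third is at most $2\hat k^2$ where $u_t\le\delta$, and at most $C4^{-ir}\hat k^2$ where $2^{i-1}\delta<u_t\le2^i\delta$. It remains to apply \eqref{e:mass} and sum over $i\ge1$.
\end{proof}

\subsection{Local Weyl laws}
For $x=\Gamma gK$ put $\omega(x)=\#\{\gamma\in\Gamma:|g^{-1}\gamma g|\le1\}$.

\begin{lem}\label{L:weyl}
\begin{enumerate}
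\item If $\Omega\subset\Lambda^+$ is bounded, then $\mu_x(\Omega)\le C\omega(x)$.
\item If $\Omega$ is a window, then $\mu_x(\Omega)\to\mu(\Omega)$ as the injectivity radius at $x$ tends to infinity, uniformly in $(M,x)$.
\item If $\Omega$ is a compact subset of the interior of $\Lambda^+$, then $\mu_x(I(t,\delta))\ge c\delta^r$ for all $t\in\Omega$, $0<\delta\le1$ and $x\in M_{>C/\delta}$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Take $k$ adapted to $\overline\Omega$ and apply \eqref{e:pretrace} to $k*k$.

(2) Let $w\in C_c(\R^r)$ and take $k$ adapted to $\cU\cap\bp^{-1}(\mathrm{supp}\,w)$. Let $\zeta$ be a continuous function equal to $0$ on $(-\infty,\frac14]$ and to $1$ on $[\frac12,\infty)$. On $\cU$ we have $w\circ\bp=\hat k^2P(\Phi)$ for the continuous function $P(y_0,y)=\zeta(y_0)y_0^{-2}w(y/y_0)$. If $P$ is replaced by a polynomial, the integrals of $\hat k^2P(\Phi)$ against $\mu_x$ and $\mu$ agree once the injectivity radius is large. Since $\Phi$ is bounded, the Weierstrass theorem shows that $\bp_*\mu_x\to\bp_*\mu$ vaguely. The map $\bp$ is open on the interior of $\Lambda^+$, so the boundary of $\bp(\Omega)$ in $\R^r$ lies in the null set $\bp(\partial\Omega)$. The claim follows, $\bp$ being injective on $\cU$.

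(3) Let $f=f_{t,\eta}$ and consider $F=\hat f^2\,(1-(b\eta)^{-2}u_t^2)$, where $b$ is a large constant. We have $\mu(I(t,\eta))\ge c\eta^r$, so Lemma \ref{L:test} gives
$$\int F\,d\mu\ge(c-Cb^{-2})\eta^r\ge\tfrac c2\eta^r.$$
On $\cU$ the function $F$ is at most the indicator of $\{u_t<b\eta\}$, and it is the transform of a function of range $C/\eta$. Hence $\mu_x\{u_t<b\eta\}\ge\frac c2\eta^r$ for $x\in M_{>C/\eta}$. Now $\bp:\ag^*\to\R^r$ is a local diffeomorphism near $\Omega$, and $\bp$ is real and injective on $\cU$. By \eqref{e:sep}, for small $\eta$ the set $\{u_t<b\eta\}$ is therefore contained in $I(t,Cb\eta)$. We take for $\eta$ a small constant multiple of $\delta$.
\end{proof}

\section{Main estimate}\label{S:main}

In view of Theorem \ref{T:random}, we ask for a spectral gap only on the manifold where the test operator is defined. For the other theorems one takes $\Gamma_0=\Gamma$.

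\begin{prop}\label{P:main}
Let $\Omega\subset\Lambda^+$ be compact and let $\varepsilon,L>0$. There is a constant $C=C(X,\Omega,\varepsilon,L)$ with the following property. Let $M=\Gamma\bs X$ be a finite cover of a closed manifold $\Gamma_0\bs X$ with $\lambda_1(\Gamma_0\bs X)\ge\varepsilon$, and let $\bA$ be a $\Gamma_0$-invariant test operator of range $L$. If $0<\delta\le1$ and $J,J'\subset\Omega$ have diameter at most $\delta$, then for every eigenbasis of $M$,
$$\sum_{s_i\in J}\sum_{s_j\in J'}\big|\langle\bA\phi_j,\phi_i\rangle-\mathbf 1_{i=j}\langle\bA\rangle_{s_j}\big|^2\le C\delta^{r+r_0}\vol(M)+C\int_{M_{\le C/\delta}}\mu_x(J)\,dx.$$
\end{prop}

The off-diagonal terms make this a quantum mixing estimate in the sense of \cite{BLS,Hippi}. Nothing is assumed about the injectivity radius.

\subsection{Decay of correlations}
Write $G=G_1\times\dots\times G_\ell$ as a product of simple groups, of ranks $r_1,\dots,r_\ell$, and $x=(x_1,\dots,x_\ell)$ accordingly. Let $\pi$ be the right regular representation on the space $L^2_0(\Gamma_0\bs G)$ of mean zero functions, for the invariant probability measure $d\dot g$.

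\begin{lem}\label{L:decay}
There are constants $C,\beta>0$ and an integer $m$, depending only on $G$ and $\varepsilon$, such that for all smooth $b,b'\in L_0^2(\Gamma_0\bs G)$,
$$|\langle\pi(x)b,b'\rangle|\le C\|b\|_{C^m}\|b'\|_{C^m}\sum_{l=1}^\ell e^{-\beta|x_l|}.$$
The norms are defined by left-invariant differential operators.
\end{lem}

\begin{proof}
We use the following result \cite[Theorem 3.4]{KM}. For a family of unitary representations of the simple group $G_l$ that is isolated from the trivial representation, the matrix coefficients of smooth vectors are at most $Ce^{-\beta|x_l|}$ times the product of their Sobolev norms of some order $m$. The constants depend only on the family. We apply this to the family $\Pi_l$ of representations in which the time one heat kernel of $G_l/K_l$, a bi-$K_l$-invariant probability measure, acts with norm at most $e^{-\varepsilon/\ell}$.

The representation $\pi$ is a Hilbert sum of irreducible representations $\pi_1\otimes\dots\otimes\pi_\ell$. If some $\pi_l$ has no $K_l$-fixed vector, then $\pi_l\in\Pi_l$. Otherwise there is a $K$-fixed vector, whose Laplace eigenvalue is at least $\varepsilon$. Some factor contributes at least $\varepsilon/\ell$ to this eigenvalue, and again $\pi_l\in\Pi_l$. So $\pi$ is an orthogonal sum of $\ell$ subrepresentations, the $l$-th of which restricts to an element of $\Pi_l$. The projections onto them commute with $G$, hence do not increase Sobolev norms. The lemma follows.
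\end{proof}

\subsection{Centering and smoothing}
Let $\bar a$ be the mean of $a$ and put $[A](h)=\int_{\Gamma_0\bs G}A(g,gh)\,d\dot g$. This function is bi-$K$-invariant, and $\bar a+T_{[A]}$ acts on $\phi_j$ by the scalar $\langle\bA\rangle_{s_j}$. The terms in Proposition \ref{P:main} are therefore the matrix elements of $\bA^\circ=\bA-\bar a-T_{[A]}$. This operator is given by $a^\circ=a-\bar a$ and $A^\circ(g,g')=A(g,g')-[A](g^{-1}g')$. By Schur's test its norm on $L^2(M)$ is at most $C$.

Let $k$ be adapted to $\Omega$. The operator $\bA'=T_k\bA^\circ T_k$ is given by a $\Gamma_0$-invariant kernel $A'$ on $G\times G$. We set $b_h(g)=A'(g,gh)$, so that
$$b_h(g)=\int_Gk(x)a^\circ(gx)k(x^{-1}h)\,dx+\iint_{G\times G}k(x)A^\circ(gx,gy)k(y^{-1}h)\,dx\,dy.$$
Each $b_h$ has mean zero, and $b_h=0$ for $|h|>L+1$. To differentiate $b_h(gu)$ with respect to $u$ we substitute $u^{-1}x$ for $x$ and $u^{-1}y$ for $y$, and the derivatives fall on $k$. Hence $\|b_h\|_{C^m}\le C$, and Lemma \ref{L:decay} gives
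\begin{equation}\label{e:corr}
|\langle\pi(x)b_h,b_{h'}\rangle|\le C\sum_le^{-\beta|x_l|}.
\end{equation}

\subsection{Spectral side}
Pick $t\in J$ and $t'\in J'$. Apply Lemma \ref{L:test} to each simple factor and put
$$f=f_{t_1,\delta}\otimes\dots\otimes f_{t_\ell,\delta},\qquad f'=f_{t'_1,\delta}\otimes\dots\otimes f_{t'_\ell,\delta},\qquad\bB=T_f\bA'T_{f'}.$$
Since $|\hat f|,|\hat f'|\le1$ on all of $\cU$, we have $\|\bB\|\le C$ on $L^2(M)$. The kernel $B(x,y)$ of $\bB$ on $X\times X$ vanishes for $d(x,y)>R$, where $R=C/\delta$. Moreover
$$\langle\bB\phi_j,\phi_i\rangle=(\hat f\hat k)(s_i)\,(\hat f'\hat k)(s_j)\,\langle\bA^\circ\phi_j,\phi_i\rangle,$$
and the first two factors are at least $c$ when $s_i\in J$ and $s_j\in J'$.

Let $\chi$ be the indicator function of $M_{>R}$. Writing $\phi_i=\chi\phi_i+(1-\chi)\phi_i$, we find that the sum in Proposition \ref{P:main} is at most
$$C\sum_{s_i\in J}\|\bB^*\phi_i\|^2\le C\|\chi\bB\|_{\rm HS}^2+C\int_{M_{\le R}}\mu_x(J)\,dx.$$
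For $x\in M_{>R}$ the sum $\sum_{\gamma\in\Gamma}B(x,\gamma y)$ has at most one non-zero term. Therefore
$$\|\chi\bB\|_{\rm HS}^2\le\vol(M)\,\mathcal S,\qquad\text{where }\ \mathcal S=\int_{\Gamma_0\bs G}\int_G|B(g,gy)|^2\,dy\,d\dot g.$$
It remains to prove that $\mathcal S\le C\delta^{r+r_0}$.

\subsection{Geometric side}
We have
$$B(g,gy)=\iint f(z)\,b_h(gz)\,f'(h^{-1}z^{-1}y)\,dz\,dh.$$
Expand $|B|^2$ using variables $(z,h)$ and $(z',h')$, and put $x=z'^{-1}z$. Set $F=f^**f$ and $F'=f'*f'^*$. The integral over $g$ gives $\langle\pi(x)b_h,b_{h'}\rangle$. The integral over $y$ gives $F'(h^{-1}x^{-1}h')$. For fixed $x$, the integral over $z'$ gives $F(x)$. Thus
\begin{equation}\label{e:S}
\mathcal S=\iiint F(x)\,F'(h^{-1}x^{-1}h')\,\langle\pi(x)b_h,b_{h'}\rangle\,dx\,dh\,dh',
\end{equation}
where $h$ and $h'$ range over a fixed compact set.

The function $F$ is a tensor product of functions $F_l$ with $\hat F_l=\hat f_{t_l,\delta}^{\,2}$. By \eqref{e:inv}, \eqref{e:Xi} and Lemma \ref{L:test},
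\begin{equation}\label{e:F}
|F_l|\le C\delta^{r_l}\,\Xi_{G_l},\qquad\|F_l\|_2^2\le C\delta^{r_l},
\end{equation}
and the same holds for $F'$. Insert \eqref{e:corr} in \eqref{e:S} and consider the term containing $e^{-\beta|x_l|}$. Its integral over $x$ is a product of integrals over the simple factors. By the first bound in \eqref{e:F}, the factor $G_l$ contributes at most
$$C\delta^{2r_l}\int_{G_l}\Xi_{G_l}(x_l)\,\Xi_{G_l}(h_l^{-1}x_l^{-1}h_l')\,e^{-\beta|x_l|}\,dx_l\le C\delta^{2r_l}.$$
Here we used the Cauchy--Schwarz inequality, \eqref{e:Xi}, and the boundedness of $h$ and $h'$. By the second bound in \eqref{e:F} and Cauchy--Schwarz, every other factor $G_{l'}$ contributes at most $C\delta^{r_{l'}}$. Hence $\mathcal S\le C\sum_l\delta^{r+r_l}\le C\delta^{r+r_0}$, and Proposition \ref{P:main} is proved. \qed

\medskip

We shall use the proposition in the following form. Let $I\subset\Omega$ lie in a ball of radius $\delta$, and let $0<\eta\le\min(\delta,1)$. Partition $I$ into $O((\delta/\eta)^r)$ sets of diameter at most $\eta$ and keep only the diagonal terms. This gives
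\begin{equation}\label{e:diag}
\sum_{s_j\in I}\big|\langle\bA\phi_j,\phi_j\rangle-\langle\bA\rangle_{s_j}\big|^2\le C\delta^r\eta^{r_0}\vol(M)+C\int_{M_{\le C/\eta}}\mu_x(I)\,dx.
\end{equation}

\section{The thin part}\label{S:thin}

\begin{prop}\label{P:thin}
Suppose that a sequence $(M_n)$ of closed $X$-manifolds BS-converges toward $X$ and satisfies {\rm(a)}, {\rm(b)} or {\rm(c)}. Then for every $R\ge1$,
\begin{equation}\label{e:thin}
\int_{(M_n)_{\le R}}\omega(x)\,dx=o(\vol(M_n)).
\end{equation}
Consequently Weyl's law \eqref{e:weyl} holds in every window.
\end{prop}

The last assertion follows from \eqref{e:thin} and parts (1) and (2) of Lemma \ref{L:weyl}, by letting $n$ and then $R$ tend to infinity. Packing balls shows that
\begin{equation}\label{e:pack}
\omega\le C\min(1,\inj(M))^{-\dim X},
\end{equation}
which settles case (a).

\subsection{Arithmetic lattices}
Let $\Gamma$ be a torsion free, uniform, irreducible arithmetic lattice, and let $m$ be the degree of its trace field. Fr\k aczyk, Hurtado and Raimbault prove that
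$$v_M(cm)\le e^{-cm}\qquad\text{and}\qquad\inj(M)\ge c(\log2m)^{-3},$$
where $c$ depends only on $X$. The first bound is \cite[Theorem D]{FHR}. The second is deduced in \cite[\S2]{FHR} from Dobrowolski's theorem.

Along a subsequence where $m$ is bounded we are thus in case (a). Along a subsequence where $m\to\infty$, by \eqref{e:pack} the integral in \eqref{e:thin} is eventually at most $C(\log2m)^{3\dim X}e^{-cm}\vol(M_n)$. This proves case (c). By Margulis' arithmeticity theorem it also proves case (b) when $r\ge2$.

\subsection{Rank one}
The remaining case follows from the next lemma. For real hyperbolic manifolds, estimates of this kind for the heat kernel on the thin part appear in \cite{7s}.

\begin{lem}
If $r=1$ and $d=\dim X\ge4$, then $\int_{M_{\le R}}\omega\le C\vol(M_{\le R})$ for every closed $X$-manifold $M$ and every $R\ge1$.
\end{lem}

\begin{proof}
Let $\g=\mathfrak k\oplus\pg$ be the Cartan decomposition, $\vartheta$ the Cartan involution and $B_\g$ the Killing form. We use the norm $|Y|^2=-B_\g(Y,\vartheta Y)$. Put $U=\exp\{|Y|<\eta\}$. We fix $\eta$ so small that $\exp$ is injective on this ball, that $\ad Y$ is given there by the logarithmic series in $\Ad(\exp Y)-1$, and that $U$ moves $o$ by less than $1$ and less than the Margulis constant. Define $\omega_0(gK)=\#(\Gamma\cap gUg^{-1})$. Covering $\{|g|\le1\}$ by finitely many left translates of a neighborhood $V$ of $e$ with $V^{-1}V\subset U$, we see that $\omega\le C\omega_0$. Since $\{\omega_0>1\}\subset M_{\le1}$, it is enough to prove that
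\begin{equation}\label{e:tube}
\int_{\{\omega_0>1\}}\omega_0\le C\vol\{\omega_0>1\}.
\end{equation}

By the Margulis lemma, at a point where $\omega_0>1$ all the elements counted lie in a unique maximal cyclic subgroup $Z$ of $\Gamma$. Such a subgroup is its own normalizer. It therefore suffices to prove \eqref{e:tube} on each quotient $Z\bs X$, with $Z$ in place of $\Gamma$.

\emph{Linearization.} After conjugation, the axis of $Z$ is $\exp(\ag)o$ and $Z\subset\exp(\ag)Z_K(\ag)$. The centralizer $Z_K(\ag)$ is connected, because $K/Z_K(\ag)$ is a simply connected sphere. So $Z\subset\exp\hg$ for a Cartan subalgebra $\hg=\ag\oplus\mathfrak t$ with $\mathfrak t\subset\mathfrak k$. Its dimension $m$ is $\lfloor(d+1)/2\rfloor$, $d/2$, $d/4+1$ or $4$ in the real, complex, quaternionic and octonionic cases. As $d\ge4$, we always have
\begin{equation}\label{e:m}
m\le d-2.
\end{equation}
Let $\mathcal L=\{Y\in\hg:\exp Y\in Z\}$, a discrete subgroup of $\hg$. Suppose that $Y\in\g$ satisfies $\exp Y\in Z$ and $|\Ad(g^{-1})Y|<\eta$. Then $\ad Y=\log\Ad(\exp Y)$ vanishes on $\hg$, so $Y\in\hg$. Hence
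$$\omega_0(gK)=\#\{Y\in\mathcal L:|\Ad(g^{-1})Y|<\eta\}.$$

\emph{Counting along a normal ray.} We use the normal coordinates $a\exp(\tau v)o$, where $a\in\exp\ag$, $\tau\ge0$, and $v\in\pg$ is a unit vector orthogonal to $\ag$. A fundamental domain for $Z$ is obtained by restricting $a$ to an interval. The function $\omega_0$ does not depend on $a$. We fix $v$ and regard it as a function of $\tau$.

The operator $\ad v$ is symmetric. Its positive eigenvalues $\kappa_1\ge\dots\ge\kappa_{d-1}$ do not depend on $v$; let $\kappa$ be their sum. For $Y\in\hg$ the function $|e^{-\tau\ad v}Y|^2$ is convex in $\tau$, and its derivative at $0$ is $2B_\g(v,[Y,\vartheta Y])=0$. So $\omega_0$ is non-increasing, and $\{\omega_0>1\}$ is an interval $[0,\tau_0)$. Here $\tau_0<\infty$, since the displacement of a non-trivial element of $Z$ tends to infinity along the ray.

Let $\tau<\tau_0$, and apply $e^{-\tau_0\ad v}$ to the vectors $Y$ counted by $\omega_0(\tau)$. The images are $\eta$-separated, because $\omega_0(\tau_0)=1$. They lie in the image under $e^{-(\tau_0-\tau)\ad v}$ of an $m$-dimensional ball of radius $\eta$. This is an ellipsoid whose $i$-th semi-axis is at most $\eta e^{\kappa_i(\tau_0-\tau)}$. By \eqref{e:m},
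\begin{equation}\label{e:count}
\omega_0(\tau)\le Ce^{(\kappa_1+\dots+\kappa_m)(\tau_0-\tau)}\le Ce^{(\kappa-\kappa_{d-1})(\tau_0-\tau)}.
\end{equation}

\emph{Integration.} Let $S$ be the positive square root of $(\ad v)^2$ on the orthogonal complement of $v$ in $\pg$; its eigenvalues are the $\kappa_i$. Let $H$ be a unit vector of $\ag$. The Jacobi fields of our coordinates are $\cosh(\tau S)H$ and $S^{-1}\sinh(\tau S)w$, for $w$ orthogonal to $H$ and $v$. The volume density is therefore
$$j(\tau)=\det\big(S^{-1}\sinh\tau S\big)\,\langle S\coth(\tau S)H,H\rangle\asymp\min(\tau,1)^{d-2}e^{\kappa\tau}.$$
Together with \eqref{e:count} this gives
$$\int_0^{\tau_0}\omega_0(\tau)j(\tau)\,d\tau\le C\min(\tau_0,1)^{d-1}e^{\kappa\tau_0}\le C\int_0^{\tau_0}j(\tau)\,d\tau.$$
Integrating over $a$ and $v$ proves \eqref{e:tube}.
\end{proof}

\section{The Quantum Ergodicity Theorem}\label{S:QE}

\subsection{Proof of Theorem \ref{T:rate}}
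Apply \eqref{e:diag} to $I=I(t,\delta)$ with $\eta=C/R$, after replacing $\Omega$ by its closed $1$-neighborhood in $\Lambda^+$. By Lemma \ref{L:weyl}(1) and \eqref{e:pack}, the right-hand side is at most $C(\delta^rR^{-r_0}+v_M(R))\vol(M)$. Integrating Lemma \ref{L:weyl}(3) over $M_{>R}$ gives $N(M,I)\ge c\delta^r\vol(M)$. We divide one bound by the other. \qed

\subsection{The equivalence in Theorem \ref{T:iff}}
Choose $R_n\to\infty$ with $v_{M_n}(R_n)\to0$, and let $a_n$ be the indicator function of $(M_n)_{>R_n}$. By Lemma \ref{L:weyl}(2),
\begin{equation}\label{e:thick}
\sum_{s_j\in\Omega}\langle a_n\phi_j,\phi_j\rangle=\int_{(M_n)_{>R_n}}\mu_x(\Omega)\,dx\sim\mu(\Omega)\vol(M_n).
\end{equation}
The mean of $a_n$ tends to $1$. If the variance tends to $0$, the left-hand side is thus equivalent to $N(M_n,\Omega)$, and \eqref{e:weyl} follows.

Conversely, assume \eqref{e:weyl}. Subtracting \eqref{e:thick} from it we get
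$$\int_{(M_n)_{\le R_n}}\mu_x(\Omega)\,dx=o(\vol(M_n)).$$
Then \eqref{e:diag} gives $\limsup_n\Var_L(M_n,\Omega)\le C\eta^{r_0}$ for every small $\eta>0$. \qed

\subsection{Proof of Theorem \ref{T:QE}}
For a fixed window we combine Proposition \ref{P:thin} with the equivalence just proved.

For an integer $m\ge1$, let $\mathcal I_m$ be the family of balls $I(t,\delta)$ with $|t|\le m$ and $1/m\le\delta\le m$. By compactness, for every $\eta>0$ there is a finite family of balls such that each member of $\mathcal I_m$ lies between two of them whose measures have ratio at most $1+\eta$. So \eqref{e:weyl} holds uniformly on $\mathcal I_m$. In particular, for large $n$ each $I\in\mathcal I_m$ contains a proportion at least $c_m>0$ of the parameters in $I(0,2m)$, and
$$\Var_m(M_n,I)\le c_m^{-1}\Var_m(M_n,I(0,2m))\to0.$$
Choose an increasing sequence $(n_m)$ such that, for $n\ge n_m$ and $I\in\mathcal I_m$, both $\Var_m(M_n,I)$ and the relative error in Weyl's law are at most $1/m$. The sequence defined by $\delta_n=1/m$ for $n_m\le n<n_{m+1}$ has the required properties. \qed

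\subsection{Dimensions two and three}
We now construct the examples of Theorem \ref{T:iff}. For surfaces, BS-convergent sequences without spectral convergence were found in \cite{GK}. Here we also need a spectral gap.

Let $d\in\{2,3\}$ and normalize the curvature to be $-1$. For $n\ge2$ let $P_n$ be the quotient of $\HH^d$ by the principal congruence subgroup of level $2^n$ in $\mathrm{PSL}_2(\Z)$ or $\mathrm{PSL}_2(\Z[i])$. These non-compact manifolds come from a normal tower with trivial intersection, so they BS-converge toward $\HH^d$. The spectrum of $L^2_0(P_n)$ is contained in $[\frac3{16},\infty)$ \cite{Selberg,Sarnak}.

Fix $n$. The manifold $P_n$ is a smooth pointed limit of closed hyperbolic manifolds $Q_l$, in which the cusps are replaced by Margulis tubes, and $\vol(Q_l)\to\vol(P_n)$. For $d=3$ this is Thurston's Dehn filling theorem. For $d=2$ the number $3\cdot2^{2n-3}$ of cusps is even; we open them into geodesics of length $1/l$ and glue these in pairs.

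We have $\liminf_l\lambda_1(Q_l)\ge\frac3{16}$, by an argument of Colbois and Courtois \cite{CC} that we recall. The Dirichlet spectrum of a tube lies in $[\frac14,\infty)$, as does the spectrum of any cyclic quotient of $\HH^d$. Let $\phi$ be a unit eigenfunction on $Q_l$ with eigenvalue $\lambda\le\frac3{16}$. For a cutoff function $\chi$ supported in the tubes,
$$\tfrac14\|\chi\phi\|^2\le\|\nabla(\chi\phi)\|^2=\lambda\|\chi\phi\|^2+\|\phi\nabla\chi\|^2.$$
Taking $\chi$ to increase linearly from $0$ to $1$ over a distance $D$, we see that the mass of $\phi$ at depth more than $D$ is $O(D^{-2})$. Thus no mass is lost in the limit. If the claim failed, a subsequence of first eigenfunctions would converge to a non-zero eigenfunction in $L_0^2(P_n)$ with eigenvalue less than $\frac3{16}$, which is impossible.

On the other hand, the essential spectrum of $P_n$ is $[(d-1)^2/4,\infty)$. At each of its points there are arbitrarily many approximate eigenfunctions with disjoint compact supports, and these can be transplanted to $Q_l$ for large $l$. Hence $N(Q_l,I)\to\infty$ for every non-empty open interval $I\subset\Lambda^+$.

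We can therefore take $M_n=Q_l$, with $l$ so large that $\lambda_1(M_n)\ge\frac18$, that $v_{M_n}(R)\le v_{P_n}(2R)+1/n$ for $R=1,\dots,n$, and that $N(M_n,I)\ge n\vol(M_n)$ for the first $n$ intervals with rational endpoints. This is an expander family that BS-converges toward $\HH^d$. Every window contains an interval, so \eqref{e:weyl} fails in every window, and QE fails with it. \qed

\section{A bounded aperiodic limit}\label{S:counter}

We prove Theorem \ref{T:counter}. The translates of one eigenfunction by the commensurator of an arithmetic lattice all have the same parameter, and each of them descends to a congruence cover. We add them up with rapidly decreasing weights.

\subsection{The tower}
By \cite{Borel}, applied to each simple factor, there is a simply connected $\Q$-anisotropic semisimple group $\mathbf G$ with a surjection $\mathbf G(\R)\to G$ whose kernel is compact. The image $\mathcal C$ of $\mathbf G(\Q)$ is a countable dense subgroup of $G$. Let $\Gamma_n$ be the image of the principal congruence subgroup of level $(n+n_0)!$, where $n_0$ is large enough for these subgroups to be neat. Then the $\Gamma_n$ are torsion free, normal in $\Gamma_0$, and have trivial intersection. So $M_n=\Gamma_n\bs X$ satisfies $\inj(M_n)\to\infty$. It is an expander family by Clozel's theorem \cite{Clozel}. Every $\mathcal C$-conjugate of a group $\Gamma_n$ contains some $\Gamma_{n'}$.

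By Proposition \ref{P:thin}, the parameters that occur in the tower and lie in the interior of $\Lambda^+$ are dense in $\Lambda^+$. Fix one of them, $t$, and a non-zero eigenfunction $\psi$ of parameter $t$ on some $M_n$. Let $H=\{h\in G:\psi\circ h=\psi\}$. By Borel's density theorem the Lie algebra of $H$ is an ideal. This ideal is zero, since $\psi$ has a positive eigenvalue for the Laplacian of each factor. Hence $H$ is a uniform lattice.

\subsection{Separation of translates}

\begin{lem}\label{L:sep}
There is $\varepsilon>0$ such that any two distinct $G$-translates of $\psi$ are at distance at least $\varepsilon$ in $L^\infty(X)$.
\end{lem}

\begin{proof}
Put $U_\eta=\exp\{|Y|<\eta\}$. Choose $\eta$ so small that $\exp$ is a diffeomorphism on the ball of radius $2\eta$ and that every conjugate of $H$ meets $U_{2\eta}U_{2\eta}$ trivially. The pairs $(Hg,Hg')$ with $g'\notin HgU_\eta$ form a compact set. On it the function $\|\psi\circ g-\psi\circ g'\|_\infty$ is positive and lower semicontinuous, hence at least some $\varepsilon>0$.

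Suppose that $\|\psi\circ h-\psi\|_\infty<\varepsilon$. The norm is $G$-invariant, so $hg\in HgU_\eta$ for every $g\in G$. Taking $g=e$ and changing $h$ within $Hh$, we may assume that $h=\exp Y$ with $|Y|<\eta$. If $Y\ne0$, its adjoint orbit is connected and unbounded, because $G$ has no compact factor. So there is $g$ with $|\Ad(g^{-1})Y|=3\eta/2$. Write $hg=\gamma gu$ with $\gamma\in H$ and $u\in U_\eta$. Then $g^{-1}\gamma g=(g^{-1}hg)u^{-1}\in U_{2\eta}U_{2\eta}$, so $\gamma=e$ and $g^{-1}hg\in U_\eta$. This contradicts the injectivity of $\exp$. Hence $Y=0$, that is, $\psi\circ h=\psi$.
\end{proof}

\subsection{Conclusion of the proof}
Enumerate the set $\mathcal O=\{\psi\circ c:c\in\mathcal C\}$ without repetition as $\psi^{(0)},\psi^{(1)},\dots$. Choose $0<\theta<\frac12$ such that
\begin{equation}\label{e:theta}
2\|\psi\|_\infty\,\theta/(1-\theta)<\varepsilon.
\end{equation}
Let $\Psi_n$ be the sum of those terms of $\sum_i\theta^i\psi^{(i)}$ that are $\Gamma_n$-invariant. It is an eigenfunction of parameter $t$ on $M_n$, and each term occurs in it for all large $n$.

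The profinite group $\widehat\Gamma=\varprojlim\Gamma_0/\Gamma_n$ acts on $\mathcal O$ by permutations, extending the right action of $\Gamma_0$. Let $\hat\gamma$ be Haar distributed in $\widehat\Gamma$ and let $g$ be independent and uniform in a fundamental domain for $\Gamma_0\bs G$. Define
$$F_i=(\psi^{(i)}\cdot\hat\gamma)\circ g,\qquad\widetilde F=\sum_{i\ge0}\theta^iF_i.$$
The series converges in $C^\infty(X)$, uniformly in $(\hat\gamma,g)$. Since $\theta<\frac12$, we have $0<\|\widetilde F\|_\infty\le2\|\psi\|_\infty$. The sum over the indices that occur in $\Psi_n$ is the translate of $\Psi_n$ by a uniform element of $\Gamma_n\bs G$. These random translates therefore converge to $\widetilde F$. In particular the law of $\widetilde F$ is $G$-invariant, and the mean of $|\Psi_n|^2$ tends to $\sigma^2=\E|\widetilde F(o)|^2$, which is positive by invariance. So for $\psi_n=\Psi_n/\|\Psi_n\|_{L^2(M_n)}$, the measures $\nu_{\psi_n}$ converge to the law of the bounded field $F=\widetilde F/\sigma$.

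Suppose that $\widetilde F\circ h=\widetilde F$. If there were a first index $i$ with $F_i\circ h\ne F_i$, Lemma \ref{L:sep} would give $\theta^i\varepsilon\le2\|\psi\|_\infty\sum_{i'>i}\theta^{i'}$, contrary to \eqref{e:theta}. So $h$ fixes every $F_i$, and $ghg^{-1}$ fixes every element of $\mathcal O$. The pointwise stabilizer of $\mathcal O$ is discrete and is normalized by the dense group $\mathcal C$. It is therefore central in $G$, hence trivial. Thus $h=e$, and $F$ is aperiodic. \qed

\begin{unremark}
The argument only uses that $\psi$ is a non-zero function on some $M_n$ with a positive eigenvalue for the Laplacian of each factor. It applies equally to the real or the imaginary part of $\psi$, whichever is non-zero. This gives the real-valued version.
\end{unremark}

\section{Random eigenbases}\label{S:random}

We prove Theorem \ref{T:random}. Let $M_0=\Gamma_0\bs X$ be the base manifold; constants may now depend on it.

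\subsection{Covariance kernels}
Let $E\subset L^2(M_n)$ be a joint eigenspace with parameter $t(E)\in\Omega$ and orthonormal basis $(\phi_i)$. Put
$$K_E(x,y)=\frac{\vol(M_n)}{\dim E}\sum_i\overline{\phi_i(x)}\phi_i(y).$$
This kernel does not depend on the basis. As the cover is normal, it is $\Gamma_0$-invariant. Its mean on the diagonal is $1$, so $\int_{B(x,1)}K_E(z,z)\,dz\le C$ for all $x$. Summing over the basis the elliptic estimate
$$|\phi(x)|^2+|\nabla\phi(x)|^2\le C\int_{B(x,1)}|\phi|^2,$$
we find that the kernels $K_E$ are uniformly bounded and uniformly Lipschitz.

Choose a sequence $(w_m)_{m\ge1}$ in $C_c(X\times X)$ that separates continuous functions by integration, and set
$$e(E)=\sum_m2^{-m}\min\Big(1,\Big|\iint w_m\,(K_E-\varphi_{t(E)})\Big|\Big).$$
The kernel $\sum_{\gamma\in\Gamma_0}w_m(\gamma x,\gamma y)$ defines a multiple $\bA_m$ of a $\Gamma_0$-invariant test operator. Unfolding gives
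$$\frac1{\dim E}\sum_i\langle\bA_m\phi_i,\phi_i\rangle-\langle\bA_m\rangle_{t(E)}=\frac1{\vol(M_0)}\iint w_m\,(K_E-\varphi_{t(E)}).$$
Now \eqref{e:diag} applies with $\varepsilon=\lambda_1(M_0)$, and the sequence $(M_n)$ is uniformly discrete. By Proposition \ref{P:thin} and the Cauchy--Schwarz inequality we obtain
\begin{equation}\label{e:most}
\frac1{N(M_n,\Omega)}\sum_{t(E)\in\Omega}\dim(E)\,e(E)\to0.
\end{equation}

\subsection{Conclusion of the proof}
Each member of a Haar distributed basis of $E$ is uniform on the unit sphere of $E$. By \eqref{e:most} and the compactness of $\overline\Omega$, it is enough to prove the following lemma.

\begin{lem}
Consider a sequence of eigenspaces $E$ as above with $e(E)\to0$ and $t(E)\to t$, and let $\phi$ be uniform on the unit sphere of $E$. Then $\E\,\mathsf d(\nu_\phi,\nu_{{\rm Gauss},t(E)})\to0$.
\end{lem}

\begin{proof}
By the Arzel\`a--Ascoli theorem, $K_E\to\varphi_t$ locally uniformly. As $\Gamma_0$ is cocompact, $K_E(gx,gy)\to\varphi_t(x,y)$ uniformly in $g\in G$. The matrix $(\varphi_t(x_a,x_b))$ is invertible for any finite number of points $x_a$ that are far enough apart, whereas $K_E$ has rank $\dim E$. Hence $\dim E\to\infty$.

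Let $\xi=(\vol(M_n)/\dim E)^{1/2}\sum_iz_i\phi_i$, where the $z_i$ are independent standard complex Gaussian variables. We may take $\phi=\xi/\|\xi\|$, and $\|\xi\|^2/\vol(M_n)\to1$ in probability. Let $g,g'$ be independent and uniform in $\Gamma_n\bs G$. Given $(g,g')$, the pair $(\xi\circ g,\xi\circ g')$ is complex Gaussian. The covariance of each component tends to $\varphi_t$. The cross covariance tends to $0$ in probability, since
$$\E|K_E(gx,g'y)|^2=1/\dim E.$$
Moreover $\E|\xi(gx)|^2=1$, so elliptic estimates show that the laws of these pairs are tight in $C^\infty(X)^2$. Thus $\sqrt{\vol(M_n)}(\phi\circ g,\phi\circ g')$ converges in law to a pair of independent Gaussian waves of parameter $t$.

For a bounded continuous real function $\Theta$ on $C^\infty(X)$, it follows that
$$\E\,\nu_\phi(\Theta)\to\nu_{{\rm Gauss},t}(\Theta),\qquad\E\big[\nu_\phi(\Theta)^2\big]\to\nu_{{\rm Gauss},t}(\Theta)^2.$$
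So $\nu_\phi(\Theta)\to\nu_{{\rm Gauss},t}(\Theta)$ in probability. Weak convergence is determined by countably many $\Theta$, hence $\E\,\mathsf d(\nu_\phi,\nu_{{\rm Gauss},t})\to0$. Finally $\nu_{{\rm Gauss},t(E)}\to\nu_{{\rm Gauss},t}$, again by convergence of covariances and tightness.
\end{proof}

\section{Open problems}\label{S:problems}

The eigenfunctions of Theorem \ref{T:counter} are oldforms, and their parameters belong to a countable set. Theorem \ref{T:random} needs both symmetry and a random basis. We have not decided the statement that lies between the two.

\begin{problem}
Let $G$ be simple and let $(M_n)$ be a uniformly discrete expander family that BS-converges toward $X$. Does the conclusion of Theorem \ref{T:random} hold for every eigenbasis?
\end{problem}

In passing from Proposition \ref{P:main} to \eqref{e:diag} we discard all off-diagonal terms, and we do not know how much is lost.

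\begin{problem}
Is the term $R^{-r_0}$ in Theorem \ref{T:rate} optimal?
\end{problem}

\end{document}
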